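# The Collapse of Random Groups at Density One Half

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma(n,p)$ be the random triangular group on $n$ generators. We prove that it passes from infinite to trivial at $p=c_*n^{-3/2}$, where $c_*=0.01553\ldots$ is an explicit algebraic number. For $p=cn^{-3/2}$ with $0<c<c_*$ the group is relatively hyperbolic, but it contains $\mathbb Z^2$ with probability bounded away from zero. For Gromov's density model with relators of length $\ell$, we prove that the collapse occurs at distance of order $\log\ell/\ell$ from density $1/2$.

## 1. Introduction

How many random relations a group can absorb before it collapses is one of the first questions in the theory of random groups. Fix $k\ge2$ and put $\lambda=2k-1$. In Gromov's *density model* one takes $k$ generators and $\lfloor\lambda^{d\ell}\rfloor$ independent, uniformly random reduced words of length $\ell$ as relators. Gromov [Gr] and Ollivier [Ol] proved that the group is infinite and hyperbolic for fixed $d<1/2$, and has order at most two for fixed $d>1/2$. These statements hold a.a.s., that is, with probability tending to one. To our knowledge, the following is the best description of the transition. Its second part builds on an argument of Kozma.

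**Theorem 1.1** ([D+]). *Let $d=\frac12-f(\ell)$. The group is a.a.s. infinite and hyperbolic if $f\ge10^5(\log_\lambda\ell/\ell)^{1/3}$. It a.a.s. has order at most two if $f\le\frac{\log_\lambda\ell}{4\ell}-\frac{\log_\lambda\log_\lambda\ell}{\ell}$.*

In the *triangular model* the relators are short and the number of generators grows. The group $\Gamma(n,p)$ has a generating set $S$ of size $n$, and each cyclically reduced word of length three is a relator independently with probability $p$. Żuk [Ż] located the collapse at $p=n^{-3/2+o(1)}$. This was refined by Antoniuk, Łuczak and Świątkowski, and then by Antoniuk, Friedgut and Łuczak.

**Theorem 1.2** ([AŁŚ], [AFŁ]). *There is a bounded function $c(n)$ such that, for every $\varepsilon>0$, the group $\Gamma(n,p)$ is a.a.s. nontrivial if $p\le(1-\varepsilon)c(n)n^{-3/2}$ and a.a.s. trivial if $p\ge(1+\varepsilon)c(n)n^{-3/2}$.*

The proof does not identify $c(n)$, and the known lower bounds allow it to tend to zero. The conjectural picture in these papers is that $c(n)$ is a positive constant, with a hyperbolic group below the threshold. So we have the following problems.

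**Question 1.1.** Does $c(n)$ converge, and to what? Is $\Gamma(n,p)$ hyperbolic below the threshold?

**Question 1.2.** What is the order of $\frac12-d$ at the collapse in the density model?

Our approach comes from the work of Chakraborty, Choi and Nag [CCN] on counting elements of fixed genus. Their method of *combinatorial reduction* shows that two different pairings of the positions of a word cost degrees of freedom. A single quadratic pairing therefore dominates, and the count reduces to a count of trivalent fat graphs. We apply this principle to the pairings that a van Kampen diagram induces on the positions of a repeated relator.

### 1.1. Main results

Put
$$u_0=2\cos\frac{4\pi}9,\qquad \rho=\sqrt{\frac{u_0(1-u_0)(2-u_0)}{4(1+u_0)}}=0.2636\ldots,\qquad c_*=\frac{\rho}{12\sqrt2}=0.01553\ldots$$

**Theorem A.** *Let $p=cn^{-3/2}$, where $c>0$ is constant.*

1. *If $c<c_*$, then a.a.s. $\Gamma(n,p)$ has a non-elementary torsion-free hyperbolic quotient. In particular it is infinite.*
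2. *If $c>c_*$, then a.a.s. $\Gamma(n,p)$ is trivial.*

So the first half of Question 1.1 has a positive answer. The second half has a negative one.

**Theorem B.** *Let $p=cn^{-3/2}$ with $0<c<c_*$.*

1. *There is a random set $W\subset S$, of size bounded in probability, such that a.a.s. $\Gamma(n,p)$ is hyperbolic relative to $\langle W\rangle$.*
2. *The probability that $\Gamma(n,p)$ is torsion-free and hyperbolic is bounded away from zero as $n\to\infty$. So is the probability that it contains $\mathbb Z^2$.*

*If instead $p=o(n^{-3/2})$, then a.a.s. $\Gamma(n,p)$ is torsion-free and hyperbolic.*

**Theorem C.** *In the density model, with reduced or with cyclically reduced relators, the group is a.a.s. infinite, torsion-free and hyperbolic whenever*
$$d\le\frac12-150\,\frac{\log_\lambda\ell}{\ell}.$$

Together with Theorem 1.1, this answers Question 1.2: the order is $\log\ell/\ell$.

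**Remark 1.3.** We prove nothing at $c=c_*$, and we do not determine the best constant in Theorem C. The counts of [CCN] show that, for even $\ell$, a random relator is a commutator with probability of order $\ell^3\lambda^{-\ell/2}$. This suggests that the best constant is $3$.

### 1.2. Interpreting the threshold using fat graphs

Throughout, put
$$M=2n,\qquad\theta=6pM^{3/2}=12\sqrt2\,c.$$
Consider a closed surface made of $F$ triangles. Its edges can be labelled by letters in $M^{3F/2}$ ways. Each face is then a relator, up to rotation and inversion, with probability about $6p$. So the expected number of labellings by relators is about $\theta^F$, whatever the genus.

Relators are cyclically reduced, so the dual trivalent fat graph of such a sphere has no loop. The number of planar loopless trivalent fat graphs with $F$ vertices grows like $\rho^{-F}$. Hence the expected number of spheres diverges when $\theta>\rho$, that is, when $c>c_*$. Below this value the expected number of tori is bounded but does not tend to zero, which explains Theorem B.

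Luria and Peled [LP] used an enumeration of planar triangulations in a similar way, to bound from above the threshold for simple connectivity of random 2-complexes. The main difficulty for us is the matching lower bound.

### 1.3. Overview of proofs

#### 1.3.1. Organization of the paper

Section 2 defines diagrams and counts surfaces. Theorem A(2) is proved in Section 3. Theorems A(1) and B are proved in Section 4, and Theorem C in Section 5. These three sections can be read independently. The letter $C$ denotes constants that may change from line to line.

#### 1.3.2. Upper bounds

Above the threshold, discs with a single boundary edge kill a large multiple of $\sqrt n$ generators. A relator with two trivial letters kills its third letter, and this process spreads to every generator.

#### 1.3.3. Lower bounds

The heuristic of Section 1.2 fails for diagrams that repeat a relator. As in Ollivier [Ol] and Babson–Hoffman–Kahle [BHK], we sort relators by multiplicity and consider, for each $s$, those used at least $s$ times. We then take the union bound over these sets separately, instead of over whole diagrams. This alone proves Theorem C.

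The constant in Theorem A requires combinatorial reduction. If the copies of a position are often glued to different partners, then one of these sets involves too few generators to occur. So a diagram with short boundary follows a single pairing almost everywhere. That pairing assembles each set into a surface with distinct faces, small genus and short boundary. Such surfaces are no more numerous, on the exponential scale, than spheres.

## 2. Preliminaries

**Definition 2.1.** A *gluing* $Z$ consists of finitely many polygons, called *faces*, with some sides identified in disjoint pairs, in either direction. It is a compact surface. Unpaired sides are *free*. We write $|Z|$ for the number of faces, $\beta(Z)$ for the number of free sides, and $V(Z)$ for the number of interior vertices. The *degree* of a vertex is its number of corners.

A gluing is *planar* if each component embeds in the sphere. The *Euler genus* of a connected gluing is $2-\chi(Z)$ minus the number of boundary circles. The *dual graph* has a vertex for each face and an edge for each identified pair.

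A gluing of triangles is *admissible* if no interior vertex has degree one. Every gluing of triangles satisfies
$$\chi(Z)=V(Z)-\tfrac12|Z|+\tfrac12\beta(Z).\tag{2.1}$$

**Definition 2.2.** Fix a list of relators. A *position* is a relator together with the place of one of its letters. A *diagram* is a gluing in which each face is labelled by a relator, so that its sides correspond to the positions of that relator, and identified sides carry the same directed letter.

A diagram is *reduced* if no two identified sides correspond to the same position. The *multiplicity* of a relator, and of each of its positions, is the number of faces it labels. A diagram is *simple* if no multiplicity exceeds one.

In the triangular model, a *triangle* is a class of cyclically reduced words of length three under rotation and inversion. Fix one word in each class. Let $R$ be the set of triangles containing a chosen relator, so that $\Gamma(n,p)=\langle S\mid R\rangle$. Triangles belong to $R$ independently, with probability at most $6p$. The probability is $(6+o(1))p$ if the three generators are distinct. Every diagram over $R$ is admissible.

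### 2.1. Some background on isoperimetry

We use the following standard facts.

- The faces of a van Kampen diagram of least area for a word $v$ form a reduced planar diagram with at most $|v|$ free sides.
- A finite presentation with a linear isoperimetric inequality defines a hyperbolic group.
- If no reduced diagram is a sphere, the presentation complex is aspherical [Ge]. The group is then torsion-free. If the complex has Euler characteristic greater than one, the group is neither trivial nor $\mathbb Z$.

We also use the separator theorem [LT], [GHT], [DMW]. It says that a graph with $j$ vertices and Euler genus $\gamma$ has a set of at most $C\sqrt{(\gamma+1)j}$ vertices whose removal leaves components with at most $2j/3$ vertices.

**Lemma 2.3.** *Let a graph with $F$ vertices be embedded in a surface of Euler genus $\gamma$, and let $h\ge1$. One can remove at most*
$$C\big(F/\sqrt h+\sqrt{\gamma F}\log(3F)\big)$$
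*vertices so that every remaining component has at most $h$ vertices. Here $C$ is absolute.*

*Proof.* Consider the integers $j$ with $(3/2)^{j+1}>h$ in decreasing order. At stage $j$, apply the separator theorem to each component whose size lies in $((3/2)^j,(3/2)^{j+1}]$. There are at most $(2/3)^jF$ such components. They are disjoint, so their Euler genera sum to at most $\gamma$. By the Cauchy–Schwarz inequality, stage $j$ removes at most $C(\sqrt{\gamma F}+(2/3)^{j/2}F)$ vertices. Sum over the at most $C\log(3F)$ nonempty stages. ∎

Applying this to the dual graph, and ungluing all sides of the removed faces, gives the following.

**Corollary 2.4.** *A planar gluing $D$ of $\ell$-gons can be cut into components with at most $h$ faces, creating at most $C\ell|D|/\sqrt h$ new free sides.*

### 2.2. Counting gluings

Let $a_F$ be the number of admissible spheres with $F$ faces, rooted at a directed side. Equivalently, $a_F$ counts rooted planar trivalent maps with $F$ vertices and no loop.

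**Lemma 2.5.** $\limsup a_F^{1/F}=1/\rho$.

*Proof.* Consider planar maps with two distinguished unweighted univalent vertices, called legs, and with other vertices of degree $1$ or $3$, weighted by $z_1$ and $z_3$. By [BDG], their generating function $U$ is determined by
$$U=1+2z_3UT,\qquad T=z_1+z_3(T^2+2U).$$
A trivalent vertex carrying a loop can be exchanged for a univalent vertex, and conversely. So the substitution $z_3=z$, $z_1=-z$ cancels every map with a loop or a weighted univalent vertex.

After this substitution, $U$ counts loopless trivalent maps with two legs. These have the same exponential growth as $a_F$. Indeed, one can attach two legs to the root edge of a rooted map, and one can close each leg with a fixed loopless map.

Put $u=2zT$. Then $U=1/(1-u)$ and
$$u=z^2\Phi(u),\qquad\Phi(u)=\frac{4(1+u)}{(1-u)(2-u)}.$$
The series $\Phi$ has positive coefficients and a pole at $1$. So the radius of convergence of $u$ in the variable $z^2$ is the maximum of $u/\Phi(u)$ on $(0,1)$ [FS, Proposition IV.5]. The maximum is attained where $u^3-3u+1=0$, that is, at $u_0$, and equals $\rho^2$. Since $u_0<1$, the series $U$ has the same radius of convergence. ∎

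Let $t(F,\beta,\gamma)$ be the number of connected admissible gluings with $F$ faces, $\beta$ free sides and Euler genus $\gamma$, up to isomorphism.

**Lemma 2.6.** *For every $\theta<\rho$ there are $\sigma<1$ and $C$ such that*
$$\theta^F\,t(F,\beta,\gamma)\le\sigma^F\exp\big(C(1+\beta+\gamma)\log^5(3F)\big).$$

*Proof.* Fix $\varepsilon>0$ with $\sigma:=e^{2\varepsilon}\theta/\rho<1$. Put $L=\log(3F)$ and $h=\lceil L^4\rceil$.

Given such a gluing, apply Lemma 2.3 to its dual graph and unglue all sides of the removed faces. At most $\gamma$ of the remaining pieces are not planar. Unglue those completely. We obtain a planar admissible gluing with $v$ free sides and at most $v+1$ components, where $v\le3F$ and
$$v\le\beta+C\big(F/L^2+\sqrt{\gamma F}\,L+\gamma L^4\big)\le\beta+C\big(F/L^2+\gamma L^4\big).$$

Cone off each boundary circle and subdivide each new triangle into three. This produces admissible spheres with $F+3v\le10F$ faces in total. The original gluing is determined by the following data:

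- the number $v$ and the sizes of these spheres;
- the spheres themselves, for which Lemma 2.5 gives at most $C^{v+1}(e^\varepsilon/\rho)^{F+3v}$ choices;
- the set of $3v$ added faces;
- the identifications among the $v$ free sides.

Apart from the spheres, these data allow at most $e^{C(v+1)L}$ choices. Therefore
$$\log t(F,\beta,\gamma)\le F\log(e^\varepsilon/\rho)+C\big((1+\beta)L+F/L+\gamma L^5\big).$$
Finally, $CF/L\le\varepsilon F+C'$ for a constant $C'$. ∎

## 3. Triangular model: Upper bounds

**Proposition 3.1.** *Let $c>c_*$ and $\mu>0$. Then a.a.s. at least $\mu\sqrt n$ generators are trivial in $\Gamma(n,cn^{-3/2})$.*

*Proof.* Since $\theta>\rho$, Lemma 2.5 gives a fixed $F$ with $a_F\theta^{F+1}>4\mu$. Put $f=F+1$.

Take a rooted admissible sphere with $F$ faces. In its dual map, insert a new trivalent vertex on the root edge, with a free leg on the side specified by the root. This produces $a_F$ distinct rooted admissible discs, each with $f$ faces and one free side.

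Label the $(3f+1)/2$ edges of such a disc by letters with pairwise distinct generators. The faces then carry distinct triangles, each involving three generators. Call the resulting set of $f$ triangles a *monogon*. If it lies in $R$, the generator on its free side is trivial.

A monogon determines its gluing, so it arises from at most two labelled rooted discs. The number $Y$ of monogons in $R$ therefore has expectation of order $\sqrt n$, and
$$\mathbb EY\ge(\tfrac12-o(1))\,a_F\,M^{(3f+1)/2}(6p)^f\ge2\mu\sqrt n$$
for large $n$.

Suppose that two monogons share $j\ge1$ triangles. The shared triangles involve at least $(3j+1)/2$ generators, since each generator occupies at most two of their positions and some generator occupies only one. So the expected number of such pairs in $R$ is
$$O\big(M^{3f+1-(3j+1)/2}\,p^{2f-j}\big)=O(\sqrt n).$$
By Chebyshev's inequality, $Y=(1+o(1))\mathbb EY$ a.a.s.

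Now suppose that two different monogons have the same free generator $x$. In their union, every other generator occupies at least two positions. Either $x$ also occupies two positions, or the monogons share the triangle containing $x$. In the second case, connectedness gives an edge of the first disc between a shared and an unshared triangle, and its generator occupies at least three positions.

In both cases, a union of $j$ triangles involves at most $3j/2$ generators. So the expected number of these pairs is $O(1)$. Hence a.a.s. the monogons kill at least $Y-o(\sqrt n)\ge\mu\sqrt n$ generators. ∎

*Proof of Theorem A(2).* Write $c=c_0+c'$ with $c_0>c_*$ and $c'>0$. Put $p'=c'n^{-3/2}$ and $\mu=128/c'$. We may assume that the relators contain independent samples of densities
$$c_0n^{-3/2},\qquad p'/2,\qquad 2^{-j-2}p'\quad(j\ge0),$$
because these sum to $p$. The first sample a.a.s. kills $t_0=\lceil\mu\sqrt n\rceil$ generators. Put $t_j=4^jt_0$.

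Suppose that we have found a set $T$ of $t_j\le n^{4/5}$ trivial generators. A generator $z\notin T$ is trivial if the sample of density $2^{-j-2}p'$ contains a word $zxy$ with $x,y\in T$. These events are independent for different $z$. The expected number that occur is at least
$$\frac n4\min\{1,\,2^{-j-2}p't_j^2\}\ge\min\Big\{\frac n4,\ \frac{2^j\mu c'}{16}\,t_j\Big\}\ge8t_j.$$
By Chernoff's bound, at least $t_{j+1}$ occur, except with probability $e^{-t_j}$.

So a.a.s. we reach more than $n^{4/5}$ trivial generators. The sample of density $p'/2$ then fails to kill a given generator with probability at most $\exp(-c'n^{1/10}/2)$. A union bound over the generators finishes the proof. ∎

## 4. Triangular model: Lower bounds

In this section $0<c<c_*$, so that $\theta<\rho$. Let $\sigma$ be given by Lemma 2.6, and put
$$K=\lfloor\log^5n\rfloor,\qquad\eta=\frac{5\log K}{\log n},\qquad\varepsilon=\tfrac12\log(1/\sigma).$$

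**Definition 4.1.** A *core* is a connected simple diagram with no free sides, with $\chi\ge0$ and at most $K$ faces, whose edges carry pairwise distinct generators.

Cores occur with probability bounded away from zero, so we shall set their generators aside.

**Definition 4.2.** Let $W\subset S$. Let $R_W$ be the set of triangles in $R$ that involve a generator outside $W$. For a set of triangles or a diagram $X$, let $g(X)$ be the number of generators outside $W$ that it involves.

A *$W$-diagram* is a nonempty reduced planar diagram $D$ over $R_W$ in which every side with generator in $W$ is free. Let $w(D)$ be the number of these sides, and let $b(D)$ be the number of other free sides.

A diagram $Z$ over $R_W$ is *quadratic* if it is simple and its glued edges carry pairwise distinct generators, none of them in $W$. Its *complexity* is
$$\tau(Z)=\beta(Z)+\sum_{Z'}\max\{0,-\chi(Z')\},$$
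where $Z'$ runs over the components of $Z$.

The main result of this section is the following.

**Proposition 4.3.** *Let $W$ be the set of generators that occur in cores over $R$. Then $|W|$ is bounded in probability, and a.a.s. every $W$-diagram satisfies*
$$b(D)\ge\frac{|D|}{2\log^2n}.$$

The proof uses two conditions on $R_W$.

**(C1)** Every $X\subset R_W$ with $|X|\le K$ satisfies $g(X)\ge(\frac32-\eta)|X|$.

**(C2)** Every nonempty quadratic diagram $Z$ with $|Z|\le K$, no component of which is a core, satisfies
$$\big(g(Z)-\tfrac32|Z|\big)\log M+\tau(Z)\log^6K\ge\varepsilon|Z|.$$

### 4.1. Combinatorial reduction

This subsection is deterministic.

**Proposition 4.4.** *Suppose that (C1) holds and that every core over $R$ involves a generator of $W$. Let $D$ be a $W$-diagram with $|D|\le K$. Then there are nonempty quadratic diagrams $Z_1,Z_2,\dots$, none having a core as a component, such that:*

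1. $\sum_s|Z_s|=|D|$;
2. $\sum_s\big(g(Z_s)-\frac32|Z_s|\big)\le\frac12b(D)$;
3. $\sum_s\tau(Z_s)\le24(1+\log K)\big(2\eta|D|+b(D)\big)$.

We set up notation for the proof. Let $X_s$ be the set of triangles of multiplicity at least $s$ in $D$.

For each generator $x\notin W$ occurring in $D$, list the positions in $X_1$ that carry $x^{\pm1}$ by decreasing multiplicity. Write these multiplicities as $m_1(x)\ge m_2(x)\ge\cdots$, padded with zeros. Put
$$r(x)=\sum_{j\ge3}m_j(x),$$
and let $b(x)$ be the number of free sides carrying $x^{\pm1}$.

Since $D$ is reduced, each side at the first position is either free or glued to a side at another position. Hence
$$m_1(x)\le m_2(x)+r(x)+b(x).\tag{4.1}$$

The generator $x$ occurs in $X_s$ exactly when $m_1(x)\ge s$, and $X_s$ has $3|X_s|$ positions. So every function $\psi$ with $\psi(0)=0$ satisfies
$$\sum_{s\ge1}\big(\psi(s)-\psi(s-1)\big)\big(g(X_s)-\tfrac32|X_s|\big)=-\frac12\sum_x d_\psi(x)-\frac12\sum_\pi\psi(m(\pi)).\tag{4.2}$$
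Here $\pi$ runs over the positions with generator in $W$, $m(\pi)$ is the multiplicity of $\pi$, and
$$d_\psi(x)=\sum_{j\ge2}\psi(m_j(x))-\psi(m_1(x)).$$

The first lemma says that few sides are left over when each generator is restricted to its first two positions.

**Lemma 4.5.** *Put $\Delta=b(D)+w(D)+\sum_xr(x)$. Then*
$$\Delta\le4(1+\log K)\big(2\eta|D|+b(D)\big).$$

*Proof.* Take $\psi(m)=m\varphi(m)$, where $\varphi(m)=1+\log(K/m)$, and $\psi(0)=0$. On $[0,K]$ this function is increasing and satisfies $m\le\psi(m)\le\varphi(1)m$. By (C1), the left side of (4.2) is at least $-\eta\varphi(1)|D|$. Therefore
$$\sum_xd_\psi(x)+w(D)\le2\eta\varphi(1)|D|.\tag{4.3}$$

Fix $x$ and omit it from the notation. Put $e=m_2+r+b-m_1$, which is nonnegative by (4.1). Summing over the nonzero $m_j$, we have
$$d_\psi=\sum_{j\ge2}m_j\log\frac{m_1}{m_j}+\varphi(m_1)(e-b)\ge\sum_{j\ge3}m_j\log\frac{m_1}{m_j}+e-\varphi(1)b.$$

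If $m_3\le\frac23m_1$, the last sum is at least $r\log\frac32\ge r/3$. Otherwise $m_1-m_2\le m_1-m_3<m_3/2\le r/2$, and so $e\ge r/2$. In both cases $d_\psi\ge r/3-\varphi(1)b$.

Substituting into (4.3) gives
$$\tfrac13\sum_xr(x)+w(D)\le\varphi(1)\big(2\eta|D|+b(D)\big),$$
which implies the lemma. ∎

For each $x$ with $m_2(x)>0$, call its first two positions a *principal pair*. For each nonempty $X_s$, construct $Z_s$ as follows. Take one face for each triangle in $X_s$. Glue the two sides of each principal pair that lies in $X_s$, matching their directed letters. The diagram $Z_s$ is quadratic.

**Lemma 4.6.** $\sum_s\beta(Z_s)\le2\Delta$ *and* $\sum_s\chi(Z_s)\ge-2\Delta$.

*Proof.* The first position of $x$ is free in $Z_s$ for $m_1(x)-m_2(x)$ values of $s$. The second position is never free. Every other position is free whenever it is present. By (4.1),
$$\sum_s\beta(Z_s)=w(D)+\sum_x\big(r(x)+m_1(x)-m_2(x)\big)\le2\Delta.$$

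Call an interior vertex of $D$ *regular* if every edge at it joins the two positions of a principal pair. Since $D$ is reduced, any other glued edge has a side at a position of index at least three. So at most $2\sum_xr(x)$ interior vertices are not regular.

Walk around a regular vertex, crossing its edges in turn. The corresponding walk in $Z_1$ crosses glued edges only and closes up. It therefore goes around an interior vertex $y$ of $Z_1$ at least once, visiting every corner at $y$.

Let $m(y)$ be the least multiplicity of a triangle with a corner at $y$. That corner has $m(y)$ copies in $D$, so at most $m(y)$ regular vertices correspond to $y$. On the other hand, $y$ is an interior vertex of $Z_s$ for every $s\le m(y)$. Thus
$$\sum_sV(Z_s)\ge V(D)-2\sum_xr(x).$$

Since $D$ is planar and has at most $\beta(D)$ boundary circles, $\chi(D)\ge-\beta(D)$. By (2.1), $V(D)\ge\frac12|D|-\frac32\beta(D)$. Using (2.1) again, together with $\sum_s|Z_s|=|D|$, we get
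$$\sum_s\chi(Z_s)\ge\sum_sV(Z_s)-\tfrac12|D|\ge-\tfrac32\beta(D)-2\sum_xr(x)\ge-2\Delta.\qquad∎$$

*Proof of Proposition 4.4.* Part (1) is immediate. Part (2) follows from (4.1) and (4.2) with $\psi(m)=m$.

A closed component of $Z_s$ involves no generator of $W$, so it is not a core. Hence it has $\chi<0$. It follows that every component with $\chi>0$ is a disc, and so has $\chi=1$ and a free side.

By Lemma 4.6, the positive Euler characteristics of components, over all $s$, sum to at most $2\Delta$. The negative ones therefore sum to at least $-4\Delta$. So $\sum_s\tau(Z_s)\le6\Delta$, and Lemma 4.5 gives (3). ∎

### 4.2. Counting in the triangular model

**Lemma 4.7.** *Let $W\subset S$ be a deterministic set of bounded size. Then (C1) and (C2) hold a.a.s., uniformly in $W$.*

*Proof.* The number of sets of $F\le K$ triangles with $g(X)=g$ is at most $n^g(7K)^{3F}$. Each lies in $R$ with probability at most $n^{-3F/2}$, since $6c<1$. As $n^\eta=K^5$, the probability that (C1) fails is at most
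$$3K\sum_{F\ge1}\big(7^3K^{-2}\big)^F=o(1).$$

For (C2), fix an admissible gluing $Z$ with components $Z^1,\dots,Z^j$, none of them closed with $\chi\ge0$. Let $F_i,\beta_i,\gamma_i,\tau_i$ be the number of faces, number of free sides, Euler genus and complexity of $Z^i$. Then $\tau_i\ge1$ and $1+\beta_i+\gamma_i\le5\tau_i$.

To specify a quadratic labelling, first go through the free sides in order. For each one, say whether it carries a given letter of $W^{\pm1}$, repeats the letter of a given glued edge or earlier free side (possibly inverted), or carries a new generator. There are at most $7K$ options per side, and they determine $g=g(Z)$. Then choose the letters, in at most $M^g$ ways.

The faces carry distinct triangles, so they all lie in $R$ with probability at most $\theta^{|Z|}M^{-3|Z|/2}$. If the inequality in (C2) fails, then
$$M^{g-3|Z|/2}<\exp\big(\varepsilon|Z|-\tau(Z)\log^6K\big).$$
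So the expected number of violating labellings of $Z$ is at most
$$\prod_i\theta^{F_i}(7K)^{\beta_i}\exp\big(\varepsilon F_i-\tau_i\log^6K\big).$$

Sum one factor over all connected gluings with given $(F_i,\beta_i,\gamma_i)$. By Lemma 2.6, the result is at most
$$\sigma^{F_i/2}\exp\Big((1+\beta_i+\gamma_i)\big(C\log^5(3K)-\tfrac15\log^6K\big)\Big)\le K^{-4}$$
for large $n$. There are $O(K^3)$ possible triples. Summing over all ordered lists of components, we find that (C2) fails with probability at most $\sum_{j\ge1}(C/K)^j=o(1)$. ∎

*Proof of Proposition 4.3.* The expected number of cores with $F$ faces is at most $\theta^F\sum_{\gamma\le2}t(F,0,\gamma)$. By Lemma 2.6,
$$\sum_F F\,\theta^F\sum_{\gamma\le2}t(F,0,\gamma)<\infty.\tag{4.4}$$
Let $H$ be the set of triangles that occur in cores. Then $\mathbb E|H|$ is bounded, so $|W|$ is bounded in probability.

Fix $j$. Consider the sets $H_0$ of at most $j$ triangles in which every generator that occurs occupies at least two positions. Such a set involves at most $\frac32|H_0|$ generators. Hence
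$$\sum_{H_0}\mathbb P(H_0\subset R)=O_j(1).$$
Let $W_0$ be the set of generators of $H_0$. The event $H_0\subset R$ is independent of $R_{W_0}$. By Lemma 4.7, the probability that $|H|\le j$ and that (C1) or (C2) fails for $W$ is therefore $O_j(1)\cdot o(1)$. Letting $j\to\infty$, we see that both conditions hold a.a.s. for the random set $W$. Assume that they hold and that $n$ is large.

Suppose that a $W$-diagram satisfies $|D|\le K$ and $b(D)\le|D|/\log^2n$. Apply (C2) to each diagram $Z_s$ of Proposition 4.4 and sum. This gives
$$\varepsilon|D|\le\tfrac12b(D)\log M+24(1+\log K)\big(2\eta|D|+b(D)\big)\log^6K\le C\,\frac{\log^8K}{\log n}\,|D|,$$
which is false for large $n$. So $b(D)>|D|/\log^2n$ whenever $|D|\le K$.

Now let $D$ be an arbitrary $W$-diagram. By Corollary 2.4, cut it into components with at most $K$ faces. Each is a $W$-diagram, so
$$b(D)+\frac{C|D|}{\sqrt K}>\frac{|D|}{\log^2n}.$$
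The proposition follows, since $\sqrt K/\log^2n\to\infty$. ∎

### 4.3. Proofs of Theorems A(1) and B

Write $\Gamma=\Gamma(n,p)$, and assume the conclusion of Proposition 4.3.

*Proof of Theorem A(1).* The group $\overline\Gamma=\Gamma/\langle\!\langle W\rangle\!\rangle$ has generators $S\setminus W$. Its relators are the words of $R_W$ with the letters of $W^{\pm1}$ deleted.

Take a nonempty reduced planar diagram over this presentation, and reinsert the deleted letters as free sides. This opens holes at interior vertices or lengthens boundary circles, so the result is a $W$-diagram. Its value of $b$ is the number of free sides of the original diagram.

By Proposition 4.3, the presentation satisfies a linear isoperimetric inequality and has no reduced sphere. Its Euler characteristic is $1-|S\setminus W|+|R_W|$. This exceeds one a.a.s., because $|R_W|$ has order $n^{3/2}$. By Section 2.1, $\overline\Gamma$ is torsion-free, hyperbolic and non-elementary. ∎

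*Proof of Theorem B.* (1) Put $\Gamma_W=\langle W\mid R\setminus R_W\rangle$. Let $v$ be a word that is trivial in $\Gamma$, and take a van Kampen diagram of least area for it. Discard the faces labelled by $R\setminus R_W$, and unglue all edges with generator in $W$.

What remains is empty or is a $W$-diagram, and $b$ is at most the number of letters of $v$ outside $W^{\pm1}$. So the number of faces labelled by $R_W$ is at most $2\log^2n$ times that number of letters.

If $v$ is a word in $W^{\pm1}$, there are no such faces. Hence $\Gamma_W$ embeds in $\Gamma$, with image $\langle W\rangle$. For general $v$, the bound says that the relative Dehn function of $\Gamma$ with respect to $\Gamma_W$ is linear. This is Osin's definition of relative hyperbolicity [Os].

(2) By (4.4), the expected number of cores is bounded by some constant $C_0$. Each is present with probability at most $1/2$. By Harris's inequality, there is no core with probability at least $e^{-2C_0}$. In that case $W=\emptyset$ and $\Gamma=\overline\Gamma$ is torsion-free and hyperbolic.

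For distinct $x,y,z\in S$, the pair of triangles $\{xyz,\ xzy\}$ forms a core homeomorphic to the torus. The expected number of such pairs in $R$ tends to $6c^2$.

Condition on the presence of one pair. No other core contains both of its triangles. The expected number of cores containing exactly one of them is at most
$$\sum_F12F\sum_{\gamma\le2}t(F,0,\gamma)\,M^{3F/2-3}(6p)^{F-1}=o(1).$$
The expected number of cores containing neither is at most $C_0$. By Harris's inequality, with conditional probability at least $e^{-2C_0}-o(1)$ the pair is the only core, and no further triangle of $R$ has all its generators in $\{x,y,z\}$.

These events are disjoint for different pairs, so their union has probability bounded away from zero. On that union,
$$\Gamma_W=\langle x,y,z\mid xyz,\ xzy\rangle\cong\mathbb Z^2,$$
and this group embeds in $\Gamma$ by the proof of (1).

Finally, suppose that $p=o(n^{-3/2})$. Couple $R$ with a larger sample of density $cn^{-3/2}$. Every core has at least two faces, so by (4.4) the expected number of cores in the larger sample is $O(c^2)$ as $c\to0$. When there is none, Proposition 4.3 applies with $W=\emptyset$ to every reduced planar diagram over the larger sample, and hence over $R$. Then $\Gamma$ is torsion-free and hyperbolic. Let $c\to0$. ∎

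## 5. Density model: Lower bounds

Let $N=\lfloor\lambda^{\ell/2}\ell^{-150}\rfloor$, and let $r_1,\dots,r_N$ be the random relators. Relators are distinguished by their indices.

**Proposition 5.1.** *A.a.s. every reduced planar diagram $D$ satisfies $\beta(D)\ge|D|/2$.*

We need a first moment estimate and a count of arcs.

**Definition 5.2.** A *pattern* consists of an ordered list of $F$ distinct indices, where $1\le F\le\ell^3$, and a list of $t\ge0$ *matches*. A match pairs an interval of positions in a listed relator with an interval of the same length in a listed relator. It is *realized* if the two subwords are equal or inverse, as the match specifies.

Order the positions first by the list and then from left to right. Let $\kappa$ be the number of positions that are matched with a strictly earlier position.

**Lemma 5.3.** *A.a.s. every pattern whose matches are all realized satisfies*
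$$\kappa\le F\log_\lambda N+(F+10t)\log_\lambda\ell.$$

*Proof.* There are at most $N^F$ lists. A match is determined by two relators in the list, two starting positions, a length and a sign. So there are at most $2\ell^9$ choices for each match.

Reveal the letters of the listed relators in order. For uniformly random reduced words, each letter takes a prescribed value with conditional probability at most $1/\lambda$. So a pattern is realized with probability at most $\lambda^{-\kappa}$. At least half of all reduced words are cyclically reduced, so $2^F\lambda^{-\kappa}$ is a valid bound in both models.

The expected number of realized patterns violating the inequality is thus at most
$$\sum_{F\ge1,\,t\ge0}(2/\ell)^{F+t}=o(1).\qquad∎$$

Each face of a diagram has a *base corner*, where its relator begins. Join two glued edges whenever they meet at an interior vertex of degree two that contains no base corner. Call the resulting chains *arcs*. Each arc gives a realized match.

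**Lemma 5.4.** *A planar diagram $D$ has at most $5|D|+2\beta(D)$ arcs.*

*Proof.* Form the planar graph with a vertex for each face and an edge for each arc, and embed each component in its own sphere. Its regions correspond to the boundary circles of $D$ and to the interior vertices at which arcs end.

The relators are reduced, so a vertex of degree one is a base corner. Hence a region with at most two sides corresponds to a boundary circle or contains a base corner. There are at most $|D|+\beta(D)$ such regions. Euler's formula now bounds the number of edges by $3|D|+2(|D|+\beta(D))$. ∎

*Proof of Proposition 5.1.* Assume the conclusion of Lemma 5.3. Suppose that $D$ is a nonempty reduced planar diagram with $|D|\le\ell^3$ and $\beta(D)\le|D|$. By Lemma 5.4, it has at most $7|D|$ arcs.

Order the relators of $D$ by decreasing multiplicity. For each relator, number the faces it labels as $1,2,\dots$. For each $s$ up to the largest multiplicity, define a pattern as follows.

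- Its list consists of the relators of multiplicity at least $s$, in the chosen order.
- Its matches come from the arcs that border a face numbered $s$ and have listed relators on both sides.

Let $F_s,t_s,\kappa_s$ be its parameters. Then $\sum_sF_s=|D|$. Each arc is used at most twice, so $\sum_st_s\le14|D|$.

Since $D$ is reduced, the two sides of a glued edge correspond to different positions. Suppose that the later position lies on a face numbered $s$. Both relators then have multiplicity at least $s$, so this position is counted in $\kappa_s$. A position and a number $s$ determine a side of $D$, so different edges are counted separately. Therefore
$$\tfrac12\big(\ell|D|-\beta(D)\big)\le\sum_s\kappa_s\le|D|\log_\lambda N+141|D|\log_\lambda\ell\le|D|\big(\tfrac\ell2-9\log_\lambda\ell\big).$$
This gives $\beta(D)\ge18|D|\log_\lambda\ell$, a contradiction for large $\ell$. So $\beta(D)>|D|$ for every nonempty reduced planar diagram with at most $\ell^3$ faces.

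For an arbitrary reduced planar diagram, Corollary 2.4 with $h=\ell^3$ now gives
$$\beta(D)+\frac{C|D|}{\sqrt\ell}\ge|D|.$$
The proposition follows. ∎

*Proof of Theorem C.* The inequality of Proposition 5.1 holds for every sublist of $r_1,\dots,r_N$. So each corresponding presentation is aspherical and satisfies a linear isoperimetric inequality. Its group is torsion-free and hyperbolic.

The full presentation has Euler characteristic $1-k+N>1$, so its group is nontrivial, and hence infinite. The group defined by any sublist maps onto it and is infinite too. ∎
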